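\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}

\title[A 3D gradient soliton with unbounded curvature]{A three-dimensional gradient Ricci soliton with unbounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a complete expanding gradient Ricci soliton on $\R^3$ with proper potential and unbounded scalar curvature. This settles the last case of the question whether complete gradient Ricci solitons of dimension at most three have bounded curvature. The example also shows that Hamilton's bound for the scalar curvature by the potential is asymptotically sharp in every dimension $n\geq 3$.
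\end{abstract}

\maketitle

\section{Introduction}
By an \emph{expander} we mean a complete expanding gradient Ricci soliton, that is, a complete connected Riemannian manifold $(M,g)$ with a smooth function $f$, the \emph{potential}, such that
\begin{equation}\label{soliton}
\nabla^2 f=\Ric+\tfrac12 g.
\end{equation}
If $\varphi_t$ is the time $-\log t$ flow of $\nabla f$, then $g(t)=t\varphi_t^*g$ solves the Ricci flow for $t>0$. By an identity of Hamilton, a constant can be added to $f$ so that the scalar curvature $R$ satisfies
\begin{equation}\label{hamilton}
R+|\nabla f|^2=f.
\end{equation}
We always use this normalization. In particular, $R\leq f$.

Bernstein and Mettler \cite{BM} proved that every complete two-dimensional gradient Ricci soliton has bounded curvature. In dimension three the same is true of shrinking solitons, which are classified \cite{CCZ}. It is also true of steady solitons, which have bounded scalar curvature and non-negative sectional curvature \cite{Chen}. To our knowledge, the case of three-dimensional expanders has remained open.

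The closest result is due to Chan \cite{Chan}, who showed that a three-dimensional expander has bounded curvature \emph{provided} its scalar curvature is bounded. Further curvature estimates for expanders may be found in \cite{CL,CH,CMZ}. As for examples, Deruelle \cite{Der} constructed expanders asymptotic to smooth cones with non-negative curvature operator, and Chan and Lee \cite{ChanLee} found positively curved expanders with exotic curvature decay. No such example can have unbounded scalar curvature, because $R$ is bounded on any expander with $\Ric\geq0$ outside a compact set -- see \cite[Section 1]{Chan}.

We smooth out the cone over a surface with cusps. The outcome is:

\begin{thm}\label{main}
There is an expander $(\R^3,g,f)$, with $f$ positive and proper, which contains points $q_j$ such that, for some constant $C$,
\[
f(q_j)\to\infty\qquad\text{and}\qquad R(q_j)\geq f(q_j)-C\sqrt{f(q_j)}.
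\]
In particular, its scalar curvature is unbounded. Moreover, $R\geq -2/f$ everywhere, and $\min f$ may be taken as large as desired.
\end{thm}

\begin{rem}
The hypothesis in Chan's theorem therefore cannot be dropped, even if the potential is proper and $R\geq-\varepsilon$ for an arbitrarily small $\varepsilon>0$.
\end{rem}

\begin{rem}
Theorem \ref{main} compares $R$ with $f$. We do not determine the growth of $R$ in terms of the distance from a point.
\end{rem}

Taking products with the Gaussian expander $(\R^{n-3},|x|^2/4)$, and using \cite{BM} when $n=2$, gives two consequences.

\begin{cor}
Let $n\geq2$. All complete $n$-dimensional gradient Ricci solitons have bounded scalar curvature if and only if $n=2$.
\end{cor}

\begin{cor}
For every $n\geq 3$ there is an expander on $\R^n$ with proper potential and $\limsup_{x\to\infty}R/f=1$.
\end{cor}

For comparison, the approach of \cite{BM} in dimension two is to use the squared length of the level circles of $f$ as a coordinate. The soliton equation then becomes a first order \textsc{ode}, which ties the geometry at the tip to the geometry at infinity. In our normalization, an expander on $\R^2$ asymptotic to a cone of angle $\nu$ satisfies
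\begin{equation}\label{angle}
\nu\,(1+\min f)=2\pi.
\end{equation}
Up to a constant factor, their coordinate is the flux of $\nabla f$ through the level set, and this makes sense without any symmetry. In dimension three, the flux satisfies a first order differential inequality, while the Gauss--Bonnet theorem on the level sets bounds it from below. This gives a one-sided version of \eqref{angle}: if the link of the asymptotic cone has small area, then $\min f$ is large (Proposition \ref{flux}).

For us, a large value of $\min f$ takes the place of the positive curvature assumed in \cite{Der}. It lets us run Deruelle's continuity method for links of small area and arbitrarily large diameter, and then let the diameter tend to infinity. In the limit, the integral curves of $\nabla f$ are so long that $|\nabla f|^2$ is somewhere much smaller than $f$. By \eqref{hamilton}, the scalar curvature is large there. The contracting cusps of Topping \cite{Top} are a related phenomenon for Ricci flow on surfaces.

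Section \ref{prop} contains the a priori estimates and Section \ref{constr} the construction.

\section{Properties of three-dimensional expanders}\label{prop}
From now on $M$ has dimension three. In this section $c$ and $C$ denote positive universal constants, unless stated otherwise. With $\Delta_f=\Delta+\nabla_{\nabla f}$, we have the standard identities
\begin{equation}\label{ids}
\Delta f=R+\tfrac32,\qquad \Delta_f f=f+\tfrac32,\qquad \Delta_fR=-R-2|\Ric|^2.
\end{equation}
Every expander satisfies $R\geq-\frac32$ \cite{Zh}. Hence $|\nabla f|^2\leq f+\frac32$, and $\sqrt{f+2}$ is $\frac12$-Lipschitz.

Suppose that $g$ has bounded curvature, and let $\mu$ be twice the least sectional curvature at a point. Apply the Hamilton--Ivey estimate \cite[Theorem 4.1]{H99} to $g(t)$ on $[t_0,1]$ and let $t_0\to0$. This gives $R\geq|\mu|(\log|\mu|-3)$ wherever $\mu<0$. Therefore
\begin{equation}\label{HI1}
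|\Rm|+|\nabla^2f|\leq C(R+2)\leq C(f+2),
\end{equation}
and all sectional curvatures are at least $-R/4$ wherever $R\geq2e^5$. At such points, for every unit vector $v$,
\begin{equation}\label{HI2}
\Delta f-\nabla^2f(v,v)=\tfrac12R+\sec(v^\perp)+1\geq\tfrac14(R+2).
\end{equation}

\subsection{Conical expanders}
Call an expander \emph{conical} if $f$ is proper and $|\nabla^k\Rm|=O(f^{-1-k/2})$ at infinity for every $k\geq0$. Set $f_t=tf\circ\varphi_t$. The next lemma is well known -- cf.~\cite{CDS} -- but we need the notation from its proof.

\begin{lem}\label{cone}
For a conical expander there are a closed Riemannian surface $(\Sigma,\gamma)$ and an identification of an open subset of $M$ with $(0,\infty)_r\times\Sigma$ such that:
\begin{enumerate}
\item $\nabla f=\frac r2\partial_r$, and each set $\{r>r_0\}$, $r_0>0$, has compact complement;
\item on $(0,\infty)\times\Sigma$, both $g(t)$ and $f_t$ extend smoothly to $t=0$, with $g(0)=g_\gamma:=dr^2+r^2\gamma$ and $f_0=r^2/4$.
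\end{enumerate}
\end{lem}

\begin{proof}
Choose $s\geq 10$ so that $|R|\leq1$ on $E=\{f>s\}$. For $t\leq1$, the map $\varphi_t$ sends $E$ into itself. By \eqref{hamilton},
\begin{equation}\label{ft}
\partial_tf_t=R\circ\varphi_t=tR_{g(t)}.
\end{equation}
Thus $|f_t-f|\leq1$ and $|\nabla^k\Rm_{g(t)}|\leq C_kf_t^{-1-k/2}$ on $E\times(0,1]$, with $C_k$ depending on $g$. So $g(t)$ and $f_t$ extend smoothly to $t=0$ on $E$. With respect to $g(t)$, the gradient of $f_t$ is the fixed vector field $\nabla f$, and
\[
|\nabla f_t|^2=f_t-t^2R_{g(t)},\qquad \nabla^2f_t=t\Ric_{g(t)}+\tfrac12g(t).
\]
With respect to $g(0)$, the function $r=2\sqrt{f_0}$ therefore satisfies $|\nabla r|=1$ and $\nabla^2r^2=2g(0)$. Hence $g(0)$ is a cone metric on $\{r\geq r_0\}$ for large $r_0$. Finally, extend the coordinates to all $r>0$ by the flow of $\nabla f$, and use self-similarity.
\end{proof}

We call $(\Sigma,\gamma)$ the \emph{link}, and write $K$ for its Gauss curvature and $A$ for its area. Since $\varphi_t(r,y)=(r/\sqrt t,y)$, the lemma gives, as $r\to\infty$,
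\begin{equation}\label{asym}
|\nabla^k(g-g_\gamma)|=O(r^{-2-k}),\qquad f=\tfrac14r^2+O(r^{-2}),\qquad fR\to\tfrac12(K-1).
\end{equation}
In particular, a connected link is determined up to isometry by the tangent cone of $g$ at infinity.

A conical expander will be called \emph{admissible} if $M$ is diffeomorphic to $\R^3$, the link is a two-sphere with $K\geq-1$, and
\[
F:=\min f\geq1000.
\]
We write $w=f-2$, $\Omega_s=\{f\leq s\}$ and $\Sigma_s=\{f=s\}$. The following is a variant of the maximum principles in \cite{Chan}.

\begin{lem}\label{mp}
On an admissible expander, $(\Delta_f+1)w^{-1}<0$. If $(\Delta_f+1)u\geq0$ and $\limsup_{x\to\infty}wu\leq a$, where $a\geq0$, then $u\leq a/w$. In particular, $R\geq-1/w$.
\end{lem}

\begin{proof}
By \eqref{ids}, $(\Delta_f+1)w^{-1}=w^{-2}\left(2|\nabla f|^2/w-\frac72\right)<0$. If $m=\sup wu>a$, then $u-m/w$ attains the maximum value $0$. This is impossible, as $(\Delta_f+1)(u-m/w)>0$. For the last claim take $u=-R$ and $a=1$, and use \eqref{ids} and \eqref{asym}.
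\end{proof}

\begin{lem}\label{balls}
On an admissible expander, $\Omega_s$ is a disjoint union of closed balls for every regular value $s$ of $f$.
\end{lem}

\begin{proof}
At a critical point $R=f\geq1000$. So by \eqref{HI2}, near the critical set $\nabla^2f$ has positive trace on every plane. Let $s'>s$ be a regular value. A $C^2$-small perturbation of $f$, supported near the critical set, is a Morse function on $\Omega_{s'}$ whose critical points have index at most one. Thus $\Omega_s$ is a disjoint union of handlebodies, and $\Omega_{s'}$ arises from it by attaching $0$- and $1$-handles. It follows that $H_1(\Omega_s)\to H_1(\Omega_{s'})$ is injective. Letting $s'\to\infty$ and using $H_1(M)=0$, we find that the handlebodies have genus zero.
\end{proof}

\subsection{The flux}
The counterpart of the coordinate used in \cite{BM} is
\[
I(s)=\int_{\Omega_s}\left(R+\tfrac32\right),
\]
which equals $\int_{\Sigma_s}|\nabla f|$ at regular values. Here is our substitute for \eqref{angle}. The upper bound is modelled on the volume monotonicity for expanders in \cite{CN}. The use of Gauss--Bonnet on level sets is in the spirit of \cite{St}.

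\begin{prop}\label{flux}
There is a universal $c_0>0$ such that every admissible expander satisfies
\[
\Vol(\Omega_s)\leq I(s)\leq5As^{3/2}\quad\text{for } s\geq1000,\qquad\text{and}\qquad AF\geq c_0.
\]
\end{prop}

\begin{proof}
By Lemma \ref{mp}, $R+\frac32\geq1$, so $\Vol(\Omega_s)\leq I(s)$. For $\phi(s)=s^{-3/2}e^{-2/s}$, the same lemma and \eqref{hamilton} give
\begin{equation}\label{mono}
\Div\left(\phi(f)\nabla f\right)=\phi(f)\left[\left(1+\frac3{2f}-\frac2{f^2}\right)R+\frac2f\right]>0.
\end{equation}
So $\phi I$ is non-decreasing along regular values. By \eqref{asym}, it tends to $4A$. This proves the upper bound for $I$.

For the last inequality it now suffices to show that $I(3F)\geq c\sqrt F$. Let $s\in(F,2F)$ be a regular value. By the Gauss equation, \eqref{HI1} and \eqref{hamilton}, the curvature of $\Sigma_s$ is at most
\[
C(R+2)\left(1+\frac{R+2}{|\nabla f|^2}\right)=C\,\frac{(R+2)(f+2)}{|\nabla f|^2}\leq 3CF\,\frac{R+2}{|\nabla f|^2}.
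\]
By Lemma \ref{balls}, the total curvature of $\Sigma_s$ is at least $4\pi$. Integrating over $s\in(F,2F)$ and using the coarea formula yields
\begin{equation}\label{GB}
\int_{\Omega_{2F}\cap\{\nabla f\neq0\}}\frac{R+2}{|\nabla f|}\geq c.
\end{equation}

To bound this integral from above, set $v=(|\nabla f|^2+\epsilon)^{1/2}$ for $\epsilon>0$. Then
\[
v\Div(\nabla f/v)=\Delta f-v^{-2}\,\nabla^2f(\nabla f,\nabla f).
\]
The right hand side is a convex combination of $\Delta f$ and of a quantity of the form \eqref{HI2}. Where $R\geq f/2$, it is therefore at least $(R+2)/4$. Elsewhere $v\geq\sqrt{F/2}$, and the right hand side is at least $-C(R+2)$ by \eqref{HI1}. So at every point
\[
\frac{R+2}{v}\leq4\Div(\nabla f/v)+CF^{-1/2}\left(R+\tfrac32\right).
\]
Integrate this over $\Omega_s$ for a regular value $s\in(2F,3F)$, and let $\epsilon\to0$. By \eqref{GB},
\[
c\leq4\Area(\Sigma_s)+CF^{-1/2}I(3F).
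\]
The average of $\Area(\Sigma_s)$ over $s\in(2F,3F)$ is at most $F^{-1}\int_{\Omega_{3F}}|\nabla f|\leq2F^{-1/2}I(3F)$. The claim follows.
\end{proof}

\subsection{Compactness}
For $0<\rho\leq1$, call a point $y$ of the link \emph{$\rho$-regular} if $\inj(y)\geq\rho$ and $|K|\leq\rho^{-2}$ on $B(y,\rho)$.

\begin{lem}\label{regular}
There is a universal $\Lambda\geq2$ with the following property. If $y$ is a $\rho$-regular point of the link of a conical expander, then on
\[
D(y,\rho)=[\Lambda/\rho,\infty)\times\bar B(y,\rho/\Lambda)
\]
we have
\[
|g-g_\gamma|+|f-\tfrac14r^2|\leq C(\rho r)^{-2}\leq\tfrac12,\qquad |\nabla^g-\nabla^{g_\gamma}|\leq C(\rho r)^{-1}.
\]
Moreover, $|\nabla^k\Rm|\leq C_kr^{-2-k}$ there, where $C_k$ depends only on $k$, $\rho$ and the $C^k$ norm of $K$ on $B(y,\rho)$.
\end{lem}

\begin{proof}
We use Lu's form \cite[Proposition 1]{Lu} of Perelman's pseudolocality theorem \cite{Per}. It says that for each $v_0>0$ there is an $\epsilon_0>0$ with the following property. Suppose a complete three-dimensional Ricci flow of bounded curvature has, at its initial time, $|\Rm|\leq r_0^{-2}$ on a ball $B(p,r_0)$ of volume at least $v_0r_0^3$. Then $|\Rm|\leq(\epsilon_0r_0)^{-2}$ on the initial ball $B(p,\epsilon_0r_0)$ for a time $(\epsilon_0r_0)^2$.

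Apply this to $g(t)$, $t\geq t_0$, with $p=(1,y)$ and $r_0=\rho/8$, and let $t_0\to0$. By Lemma \ref{cone}, for a universal $\epsilon>0$,
\[
|\Rm_{g(t)}|\leq(\epsilon\rho)^{-2}\quad\text{on}\quad B_{g_\gamma}(p,\epsilon\rho)\times[0,(\epsilon\rho)^2].
\]
On the ball of half the radius, Shi's local estimate gives $|\nabla\Rm_{g(t)}|\leq C\rho^{-2}t^{-1/2}$. Integrating in time and using \eqref{ft}, we get
\[
|g(t)-g_\gamma|\leq Ct\rho^{-2},\qquad|f_t-f_0|\leq Ct^2\rho^{-2},\qquad|\nabla^{g(t)}-\nabla^{g_\gamma}|\leq C\rho^{-1}.
\]
The version of Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} bounds $|\nabla^k\Rm_{g(t)}|$ by $C_k$ there, up to $t=0$. Now set $t=r^{-2}$ and rescale.
\end{proof}

The next result needs no bound on the diameter of the links.

\begin{prop}\label{compact}
Fix $\rho\in(0,1]$ and $r_*\geq2\Lambda/\rho$. Let $(M_i,g_i,f_i)$ be admissible expanders whose links have area at most $1$ and contain $\rho$-regular points $y_i$. Then a subsequence, based at $p_i=(r_*,y_i)$, converges smoothly to an expander $(M,g,f)$ such that $f$ is proper and $M$ is diffeomorphic to $\R^3$.
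\end{prop}

For properness we need to rule out collapsing where $\nabla f$ is small.

\begin{lem}\label{noncollapse}
For each $s$ there is a $\sigma>0$ such that, on every admissible expander, $f(x)\leq s$ and $|\nabla f|(x)\leq\sigma$ imply $\inj(x)\geq\sigma$.
\end{lem}

\begin{proof}
On any ball of fixed radius about a point of $\Omega_s$, the curvature, the potential and all their derivatives are bounded independently of the expander. This follows from the Lipschitz bound for $\sqrt{f+2}$, from \eqref{HI1}, and from Shi's estimates for $g(t)$, $t\in[\frac12,1]$.

Suppose there are admissible expanders with points $x_i$ such that $f_i(x_i)\leq s$, $|\nabla f_i|(x_i)\to0$ and $\inj(x_i)\to0$. Fix $a>0$ much smaller than the curvature scale. Pull back $g_i$ and $f_i$ by $\exp_{x_i}$ to the ball $B_{8a}\subset\R^3$. Along a subsequence they converge smoothly to $\tilde g$ and $\tilde f$, and the finite sets $O_i=\exp_{x_i}^{-1}(x_i)\cap\bar B_{4a}$ converge in the Hausdorff sense to a set $O$. On $O$ we have $\tilde f=\tilde f(0)$ and $d\tilde f=0$.

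There are geodesic loops at $x_i$ of length $\ell_i\to0$. Each defines an isometric embedding $T_i:B_{4a}\to B_{8a}$, without fixed points, such that $\exp_{x_i}\circ T_i=\exp_{x_i}$ and $|T_i(0)|=\ell_i$. If the points $T_i^m(0)$, $m\geq0$, all stayed in $B_a$, they would form a finite $T_i$-invariant set, whose center of mass would be fixed. So they leave $B_a$, in steps of length $\ell_i$. Consequently, in every neighborhood of $0$ the set $O$ contains a connected subset with more than one point.

By \eqref{HI2}, $\nabla^2\tilde f(0)$ has at least two positive eigenvalues. Choose linear coordinates $(u,v)\in\R^2\times\R$ with $\partial_u^2\tilde f>0$ near $0$. Near $0$, the set $\{\partial_u\tilde f=0\}$ is then a smooth curve which contains $O$. So $O$ contains an arc of this curve. Near an interior point $q$ of the arc, $d\tilde f$ vanishes only on $O$, and for some $b>0$
\[
\tilde f\geq\tilde f(q)+4b\dist(\cdot,O)^2.
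\]

Choose $q_i\in O_i$ with $q_i\to q$, and fix a small $\epsilon>0$. If $\dist(z,x_i)=\epsilon$, lift a minimal geodesic from $x_i$ to $z$ to one starting at $q_i$. Its endpoint has distance exactly $\epsilon$ from $O_i$. Hence, for large $i$,
\[
f_i\geq f_i(x_i)+3b\epsilon^2\quad\text{on }\partial B(x_i,\epsilon).
\]
For $\lambda\in[b\epsilon^2,2b\epsilon^2]$, the component of $\{f_i\leq f_i(x_i)+\lambda\}$ containing $x_i$ therefore lies in $B(x_i,\epsilon)$. For almost every $\lambda$ its boundary is a sphere, by Lemma \ref{balls}. Points of this sphere lift to points near $q$ at a definite distance from $O$, so $|\nabla f_i|$ has a uniform positive lower bound on it. The spheres thus have uniformly bounded curvature, and by Gauss--Bonnet their areas are bounded below. By the coarea formula, so is $\Vol B(x_i,\epsilon)$. By the Cheeger--Gromov--Taylor estimate \cite{CGT}, this contradicts $\inj(x_i)\to0$.
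\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
By Lemma \ref{regular}, $f_i(p_i)$ is bounded above and $\Vol B(p_i,1)$ is bounded below. Together with the bounds at the start of the previous proof, this gives a subsequence converging to an expander $(M,g,f)$ with $f\geq1000$. By Proposition \ref{flux}, the sublevel sets of $f$ have finite volume.

Fix $s$, take $\sigma$ from Lemma \ref{noncollapse}, and let $Z=\{f<s,\ |\nabla f|<\sigma\}$. The unit balls centered in $Z$ have a uniform lower volume bound and lie in a fixed sublevel set. So $Z$ is bounded. From any point of $\{f<s\}$, the integral curve of $-\nabla f$ reaches $Z$ within length $s/\sigma$. Hence $\{f<s\}$ is bounded, and $f$ is proper.

Now let $s$ be large and a regular value of $f$ and of every $f_i$. The component of $\Omega_s$ containing the base point is compact. It is therefore diffeomorphic to the corresponding component in $M_i$ for large $i$, which is a ball by Lemma \ref{balls}. So $M$ is exhausted by nested smooth balls, and is diffeomorphic to $\R^3$.
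\end{proof}

\section{The construction}\label{constr}
We first produce enough admissible expanders. The scheme is that of \cite{Der}; see also \cite{BC} for a deformation theory in dimension four with non-negative scalar curvature. Our cones have negative scalar curvature in places, so we give the details. In Sections \ref{linear} and \ref{deform}, constants may depend on the expander.

\subsection{The linearized operator}\label{linear}
Fix an admissible expander. Let $\mathcal C^j$ be the space of functions, or of symmetric $2$-tensors, with finite norm $\|h\|_j=\|fh\|_{C^{j,1/2}(M)}$. We use the following Schauder estimate \cite[Section 2.2]{Der}. On an expander with bounded curvature, positive injectivity radius and proper potential, $\Delta_f$ has a bounded right inverse
\[
G:\mathcal C^0\to\mathcal C^2.
\]

For a $2$-tensor $h$, not necessarily symmetric, let $\Rm(h)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\Rm(g)=\Ric$. Set $Lh=\Delta_fh+2\Rm(h)$.

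\begin{lem}\label{barrier}
There are functions $V$ and $u$, with $u$ bounded, $\inf u>0$ and $|\nabla u|+|\nabla^2u|\leq C/w$, such that
\[
2\langle\Rm(h),h\rangle\leq V|h|^2\quad\text{for all $2$-tensors $h$},\qquad(\Delta_f+V)u\leq-1/w.
\]
Consequently, a $2$-tensor which solves $Lh=0$ and tends to zero at infinity vanishes, and $L$ has a bounded right inverse $\mathcal C^0\to\mathcal C^2$.
\end{lem}

\begin{proof}
Every three-dimensional algebraic curvature tensor with $R>0$ satisfies
\begin{equation}\label{AC}
R\,\langle\Rm(h),h\rangle\leq|\Ric|^2|h|^2.
\end{equation}
For symmetric $h$ this is the inequality of Anderson and Chow \cite{AC}. On skew tensors, the eigenvalues of $\Rm$ are the principal sectional curvatures $k_1,k_2,k_3$, and $|\Ric|^2=\frac14R^2+k_1^2+k_2^2+k_3^2\geq Rk_i$. As $\Rm$ preserves the splitting into symmetric and skew tensors, \eqref{AC} holds for all $h$.

Let $U=R+3/w$. By Lemma \ref{mp}, $2/w\leq U\leq C/w$. Add to $\Rm$ the tensor of constant curvature $1/(2w)$. The sum has Ricci tensor $\Ric+g/w$ and scalar curvature $U$. So \eqref{AC} gives, for $|h|=1$,
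\[
2\langle\Rm(h),h\rangle\leq\frac{2|\Ric+g/w|^2}{U}+\frac1w\leq\frac{2|\Ric|^2}U+\frac5w=:V.
\]
By \eqref{ids} and Lemma \ref{mp}, $(\Delta_f+V)U\leq-U+5U/w\leq-\frac34U$. Since $V\leq CU$, the function $u=U+\epsilon$ has the required properties for small $\epsilon>0$.

Suppose $Lh=0$, $h\to0$ at infinity, and $h\not\equiv0$. Then $|h|/u$ attains a maximum $m>0$. At the maximum point, Kato's inequality gives
\[
0\geq\Delta_f(|h|-mu)\geq-V|h|-m\Delta_fu=-m(\Delta_f+V)u>0,
\]
which is absurd. It follows that $LG=1+2\Rm\circ\, G$ is injective on $\mathcal C^0$. Since $\Rm$ and $\nabla\Rm$ tend to zero at infinity, $\Rm\circ\, G$ is compact. So $LG$ is invertible, and $G(LG)^{-1}$ is the desired right inverse.
\end{proof}

\subsection{Deforming the link}\label{deform}

\begin{prop}\label{open}
Let $(M,g,f)$ be admissible, with link $\gamma$ and $F>1000$. Then every smooth metric $\gamma'$ sufficiently close to $\gamma$ in $C^3$ is the link of an admissible expander.
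\end{prop}

\begin{proof}
\emph{Step 1: a nearby soliton.} Let $\eta=\|\gamma'-\gamma\|_{C^3}$. Fix a cutoff function $\chi(r)$ which vanishes for $r\leq1$ and equals $1$ for $r\geq2$. Set $k=\chi r^2(\gamma'-\gamma)$ and $\bar g=g+k$. For $g'=\bar g+h$, define the DeTurck vector field and operator
\[
W^l=g'^{ij}\left(\Gamma(g')-\Gamma(\bar g)\right)^l_{ij},\qquad P(g')=-2\Ric(g')+\mathcal L_Wg'.
\]
We will solve
\begin{equation}\label{deturck}
P(g')+\mathcal L_{\nabla f}g'-g'=0,
\end{equation}
where $\nabla f$ is still the gradient with respect to $g$. By \eqref{soliton}, $\Delta_Lh+\mathcal L_{\nabla f}h-h=Lh$, where $\Delta_L$ is the Lichnerowicz Laplacian of $g$. So \eqref{deturck} reads $Lh+e+Q(h)=0$, with
\[
e=2\Ric(g)-2\Ric(\bar g)+\mathcal L_{\nabla f}k-k,\qquad Q(h)=P(\bar g+h)-P(\bar g)-\Delta_Lh.
\]
We have $|\nabla^jk|\leq C\eta f^{-j/2}$ for $j\leq3$, and $\mathcal L_{\nabla f}k=k$ for $r\geq2$. Hence $\|e\|_0\leq C\eta$. The operator $Q$ does not involve $\nabla f$. It vanishes at $h=0$, and so does its linearization when $k=0$. Thus, for small $\eta$ and small $h_1,h_2\in\mathcal C^2$,
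\[
\|Q(h_1)-Q(h_2)\|_0\leq C\left(\eta+\|h_1\|_2+\|h_2\|_2\right)\|h_1-h_2\|_2.
\]
Lemma \ref{barrier} and the contraction principle give a solution with $\|h\|_2\leq C\eta$. It is smooth by elliptic regularity. The complete metric $g'$ and the vector field $X=\nabla f+W$ satisfy
\[
\tfrac12\mathcal L_Xg'=\Ric(g')+\tfrac12g',\qquad |W|+|\nabla W|\leq C\eta/f.
\]

\emph{Step 2: the soliton is gradient.} In this paragraph all operations refer to $g'$. Write $\nabla_iX_j=R_{ij}+\frac12g'_{ij}+\omega_{ij}$, so that $2\omega=dX^\flat$. The contracted Bianchi identity gives $\Delta X+\Ric(X)=0$, and hence
\begin{equation}\label{curl}
\nabla^i\omega_{ij}+X^i\omega_{ij}=\tfrac12X_j-\tfrac12\nabla_j\left(R+|X|^2\right).
\end{equation}
As $\omega$ is closed, applying $d$ gives $\Delta_L\omega+\mathcal L_X\omega=\omega$. The terms of $\mathcal L_X\omega$ quadratic in $\omega$ cancel, which leaves
\[
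\Delta\omega+\nabla_X\omega+2\Rm(\omega)=0.
\]

Since $k(\nabla f,\cdot)=0$, we have $X^\flat=df+h(\nabla f,\cdot)+g'(W,\cdot)$. Therefore $|\omega|=O(f^{-1/2})$. Also $|g'-g|+|\nabla g'|\leq C\eta$ and $|\Rm_{g'}-\Rm_g|\leq C\eta/w$. So with $u,V$ from Lemma \ref{barrier} and $V'=V+C\eta/w$, for small $\eta$,
\[
2\langle\Rm_{g'}(\omega),\omega\rangle_{g'}\leq V'|\omega|_{g'}^2,\qquad\Delta_{g'}u+Xu+V'u<0.
\]
The maximum principle in the proof of that lemma now shows that $\omega=0$. By \eqref{curl}, $X$ is the $g'$-gradient of $f'=R_{g'}+|X|_{g'}^2$. The formula for $X^\flat$ gives $|f'-f|\leq C\eta$. So $f'$ is proper, and $f'\geq1000$ for small $\eta$.

\emph{Step 3: the expander is conical.} Let $h(t)=t\varphi_t^*h$ on the annulus $N=\{2<r<5\}$. By \eqref{deturck}, $g(t)+k+h(t)$ solves the Ricci--DeTurck flow with background metric $g(t)+k$. This background is smooth on $N\times[0,1]$ by Lemma \ref{cone}. In local coordinates, the flow is a uniformly parabolic system
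\[
\partial_th_{ab}-a^{ij}(x,t,h)\,\partial_i\partial_jh_{ab}=B_{ab}(x,t,h,\partial h)
\]
with $a$ and $B$ smooth. Since $h\in\mathcal C^2$, we have $|\nabla^jh(t)|\leq Ct^{1-j/2}$ for $j\leq2$. So $\partial^2h$ and $\partial_th$ are bounded, and $h$ and $\partial h$ are H\"older continuous up to $t=0$, with $h(0)=0$. The local Schauder estimates up to the initial time \cite[Chapter IV]{LSU}, applied to each component and iterated, show that $h(t)$ is smooth on $N\times[0,1]$.

Rescaling gives $|\nabla^j\Rm_{g'}|=O(r^{-2-j})$ for all $j$. So $(M,g',f')$ is conical. Its link is $\gamma'$, because $g'-g_{\gamma'}\to0$ at infinity.
\end{proof}

\subsection{Links of small area}

\begin{prop}\label{exist}
There is a $\delta\in(0,1]$ such that every smooth metric $\gamma$ on $S^2$ with $K\geq-1$ and area $A\leq\delta$ is the link of an admissible expander.
\end{prop}

\begin{proof}
The normalized Ricci flow starting at $\gamma$ converges smoothly to a round metric \cite{H88,Chow}. It preserves the area and, by the maximum principle, the bound $K\geq-1$. This gives a path $\gamma_\tau$, $\tau\in[0,1]$, continuous in $C^\infty$, from a round metric $\gamma_0$ to $\gamma_1=\gamma$. Let $J$ be the set of $\tau$ for which $\gamma_\tau$ is isometric to the link of an admissible expander.

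\emph{$J$ contains $0$.} For $A\leq4\pi$, Bryant's rotationally symmetric expander on $\R^3$ with link $\gamma_0$ is conical and has non-negative curvature -- see \cite{Br} and \cite[Section 1]{Der}. We only need to check that $F\geq1000$. As $R\geq0$, the inequality \eqref{mono} holds on $\{f\geq1000\}$, so $\Vol(\Omega_{2000})\leq CA$ with $C$ universal. Suppose $F<1000$. Then the unit ball about the center of symmetry lies in $\Omega_{2000}$, and its sectional curvatures are at most $1000$. The exponential map at the center is a diffeomorphism, so this ball has a universal lower volume bound. For small $\delta$ this is a contradiction.

\emph{$J$ is open.} Take $\delta\leq c_0/2000$. By Proposition \ref{flux}, an admissible expander with link $\gamma_\tau$ has $F\geq2000$. So Proposition \ref{open} applies.

\emph{$J$ is closed.} Let $\tau_i\in J$ tend to $\tau$, and let $(M_i,g_i,f_i)$ be corresponding expanders. There is a $\rho$ for which all points of all the links are $\rho$-regular. Let $(M,g,f)$ be a limit given by Proposition \ref{compact}.

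The estimates of Lemma \ref{regular} hold uniformly on $\{r\geq\Lambda/\rho\}\subset M_i$. Since $\Delta f_i>0$, on the complement of this set we have $f_i\leq s_1:=\Lambda^2/(4\rho^2)+1$. Hence $|\nabla^k\Rm|\leq C_kf^{-1-k/2}$ on $\{f>s_1\}$, and the limit is conical.

For $s>s_1$, the level set $\{f_i=s\}$ is a graph over the link, and its normal is parallel to $\partial_r$. By Lemma \ref{regular}, it is $(1+C/s)$-bi-Lipschitz to $(S^2,4s\gamma_{\tau_i})$, with $C$ independent of $i$ and $s$. It lies within a distance from $p_i$ which is bounded independently of $i$. So $\{f=s\}$ is $(1+C/s)$-bi-Lipschitz to $(S^2,4s\gamma_\tau)$. Letting $s\to\infty$ and using \eqref{asym}, we see that the link of the limit is isometric to $\gamma_\tau$. Thus $\tau\in J$.

It follows that $J=[0,1]$.
\end{proof}

\subsection{A distance estimate}
Next we show that distances in the link bound from below the distances in the conformal metric $g/w$. The mechanism is the familiar fact that the heat equation coupled to Ricci flow preserves Lipschitz bounds -- cf.~\cite{McT}.

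\begin{lem}\label{distance}
There is a universal $\Lambda'\geq2\Lambda$ with the following property. For $j=0,1$, let $y_j$ be a $\rho_j$-regular point of the link of an admissible expander, and let $x_j=(\Lambda'/\rho_j,y_j)$. Then
\[
\dist_{g/w}(x_0,x_1)\geq\dist_\gamma(y_0,y_1)-2.
\]
\end{lem}

\begin{proof}
Let $0<\ell<\dist_\gamma(y_0,y_1)-2$. Choose a smooth $\psi:\Sigma\to[0,\ell]$ with $|\nabla\psi|\leq1$ which equals $0$ on $B(y_0,1)$ and $\ell$ on $B(y_1,1)$. Regard $\psi$ as a function independent of $r$. With $\chi$ as before, $\Delta_f(\chi\psi)\in\mathcal C^0$. So
\[
H=\chi\psi-G\Delta_f(\chi\psi)
\]
satisfies $\Delta_fH=0$ and $|H-\psi|+|\nabla(H-\psi)|=O(r^{-2})$. By the maximum principle, $0\leq H\leq\ell$. Bochner's formula and \eqref{soliton} give
\[
(\Delta_f+1)|\nabla H|^2=2|\nabla^2H|^2\geq0.
\]
Since $\limsup_{x\to\infty}w|\nabla H|^2\leq\frac14$, Lemma \ref{mp} shows that $H$ is $\frac12$-Lipschitz for the metric $g/w$. It therefore suffices to prove that $H(x_1)\geq3\ell/4$ and $H(x_0)\leq\ell/4$.

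Write $\rho=\rho_1$ and $D=D(y_1,\rho)$. Take $\zeta:\Sigma\to[0,1]$, supported in $B(y_1,\rho/\Lambda)$, with $\zeta(y_1)=1$ and $\rho|\nabla\zeta|+\rho^2|\nabla^2\zeta|\leq C$. By Lemma \ref{regular}, on $D$ we have $r^2/4-3\leq w\leq r^2/4$ and
\[
|\Delta_f\zeta|=|\Delta\zeta|\leq C(\rho r)^{-2},
\]
with $C$ universal. Recall that $\Delta_fw^{-1}\leq-w^{-1}$. So for a large universal $B$, the function $\zeta-B/(\rho^2w)$ is $\Delta_f$-subharmonic on $D$ and non-positive on $\partial D$. It is at most $1$, while $H/\ell\to1$ at infinity in $D$. The maximum principle gives
\[
H/\ell\geq\zeta-B/(\rho^2w)\quad\text{on }D.
\]
At $x_1$ the right hand side is at least $3/4$ if $\Lambda'$ is large. The same argument for $1-H/\ell$ on $D(y_0,\rho_0)$ gives $H(x_0)\leq\ell/4$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $0<\varepsilon\leq\delta/15$. On $\R\times(\R/2\pi\mathbb Z)$ consider the metric with two cusps
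\[
\gamma_\infty=dz^2+\beta(z)^2d\theta^2,\qquad\beta(z)=\frac{\varepsilon}{2+z^2}.
\]
Its area is $\sqrt2\pi^2\varepsilon<14\varepsilon$, and its curvature $-\beta''/\beta=(4-6z^2)/(2+z^2)^2$ lies in $[-1,1]$.

For large $i$, close up both cusps as follows. Cut $\beta''$ off to zero over a very short interval beyond $|z|=i$. Continue the profile linearly, and then bend it concavely, so that it ends in a linear piece which meets the axis with slope $\mp1$. Throughout, $\beta''\leq\beta$, and the caps have area $O(\varepsilon/i)$. This gives smooth metrics $\gamma_i$ on $S^2$, with $K\geq-1$ and area at most $15\varepsilon$, which agree with $\gamma_\infty$ on $\{|z|\leq i\}$. By Proposition \ref{exist}, $\gamma_i$ is the link of an admissible expander $(M_i,g_i,f_i)$.

For an integer $m\geq0$, let $y_m$ be the point $(z,\theta)=(m,0)$. There is a $c>0$, depending only on $\varepsilon$, such that for $i\geq m+2$ all points with $|z|\leq m$ are $\rho_m$-regular for $\gamma_i$, where
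\[
\rho_m=c/(1+m^2).
\]
Let $x_{m,i}=(\Lambda'/\rho_m,y_m)\in M_i$. By Proposition \ref{compact}, a subsequence of the $M_i$, based at $x_{0,i}$, converges to an expander $(\R^3,g,f)$ with proper potential. By Proposition \ref{flux} and Lemma \ref{mp},
\[
f\geq\max\{1000,\ c_0/(15\varepsilon)\},\qquad R\geq-1/w\geq-2/f.
\]
As $\varepsilon$ can be arbitrarily small, this gives the last assertion of the theorem.

For fixed $m$, the distance from $x_{0,i}$ to $x_{m,i}$ is bounded independently of $i$. Indeed, one may follow the ray over $y_0$ out to $r=\Lambda'/\rho_m$ and then move in the $z$-direction, and Lemma \ref{regular} applies along this path. After passing to a diagonal subsequence, $x_{m,i}$ therefore converges to a point $x_m$ for every $m$. By Lemmas \ref{regular} and \ref{distance}, $f(x_m)\to\infty$, and there is a $C_1$ such that for all $m\geq1$
\begin{equation}\label{final}
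w(x_m)^{1/4}\leq C_1m,\qquad\dist_{g/w}(x_0,x_m)\geq m-2.
\end{equation}

Suppose that, for some $s>\min f$,
\begin{equation}\label{false}
|\nabla f|\geq8C_1w^{1/4}\quad\text{on }\{f\geq s\}.
\end{equation}
For large $m$, follow the integral curve of $-\nabla f$ from $x_m$ until it reaches $\Omega_s$. Its length in the metric $g/w$ is
\[
\int\frac{dw}{w^{1/2}|\nabla f|}\leq\frac1{8C_1}\int_0^{w(x_m)}w^{-3/4}\,dw\leq\frac m2.
\]
Since $\Omega_s$ is compact, $\dist_{g/w}(x_0,x_m)\leq m/2+C(s)$. This contradicts \eqref{final} for large $m$.

So \eqref{false} fails for every $s$. Hence there are points $q_j$ with $f(q_j)\to\infty$ and $|\nabla f|^2(q_j)\leq64C_1^2\sqrt{f(q_j)}$. By \eqref{hamilton},
\[
R(q_j)\geq f(q_j)-64C_1^2\sqrt{f(q_j)},
\]
which completes the proof. \qed

\end{document}
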